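\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ldt}{lt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Exponential sums: estimates depending only on the degree]
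{Igusa's conjecture for exponential sums: estimates depending only on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cluckers, Musta\c{t}\u{a} and Nguyen bounded the exponential sums modulo $p^m$ of a fixed polynomial, for large $p$, with the log canonical threshold $\sigma$ as exponent. We prove such a bound for all primes and all polynomials of degree at most $d$ at once, using the threshold of the reduction modulo $p$. The constant depends only on $d$. It does not depend on the coefficients, on the number $n$ of variables, or on the residue classes over which one sums. The factor $m^{n-1}$ is lowered to $m^{\min(n,\lceil d\sigma\rceil)-1}$, which is attained. We also treat sums over solutions of congruences, and obtain exponents larger than $1$ for rational singularities.
\end{abstract}

\maketitle

\section{Introduction}

For $f\in\ZZ[x_1,\dots,x_n]$ and a positive integer $a$, put
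\[
S_f(a)=a^{-n}\sum_{x\in(\ZZ/a\ZZ)^n}\exp\big(2\pi i f(x)/a\big).
\]
Igusa \cite{Igusa} asked for estimates of $S_f(p^m)$ that are uniform in $p$. Cluckers, Musta\c{t}\u{a} and Nguyen proved in \cite[Theorem 1.5]{CMN} that
\[
|S_f(p^m)|\le c_f\,m^{n-1}p^{-\sigma(f)m}\qquad(m\ge2,\ p>M_f),
\]
where $\sigma(f)$ is the least log canonical threshold of a complex fiber of $f$. They also showed that this exponent is optimal when some fiber has non-rational singularities. The numbers $c_f$ and $M_f$ come from log resolutions of the fibers of $f$.

We remove the exceptional primes, the dependence on $f$, and the dependence on $n$. Suppose that $f$ has degree at most $d$ and is non-constant modulo $p$. Let $\sigma_p(f)$ be the least log canonical threshold of a fiber of $f$ over $\overline{\FF}_p$. Our main theorem gives
\begin{equation}\label{eq:intro}
|S_f(p^m)|\le C(d)\,m^{\lceil d\sigma_p(f)\rceil-1}\,p^{-\sigma_p(f)m}
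\end{equation}
for every prime $p$ and every $m\geq 2$. Since $\sigma_p(f)\le1$, the power of $m$ is at most $d-1$.

The right-hand side of \eqref{eq:intro} only sees $f$ modulo $p$, so we have to control all $p$-adic perturbations of $f$. We do this on a toroidal model of the universal polynomial, using inequalities for divisors over one-parameter deformations. The number of variables is then eliminated by averaging over affine subspaces of bounded dimension.

\subsection{}
We first state the geometric input. For a prime divisor $F$ over a smooth variety, let $A(F)$ be its log discrepancy. For ideals $\mathfrak b,\fa$ and real numbers $\sigma,\tau\ge0$, we say that $\mathfrak b^\sigma\fa^\tau$ is log canonical at a point $z$ if
\[
A(F)\ge\sigma\ord_F\mathfrak b+\tau\ord_F\fa
\]
for all $F$ whose center contains $z$. A factor with exponent $0$ is ignored. We use this definition, and the resulting threshold $\lct_z$, in every characteristic, working over an algebraic closure. In particular $\lct_z(0)=0$.

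\begin{defn}
Let $f$ be a polynomial and $\fa$ a polynomial ideal. The pair $(f,\fa)$ has \emph{degree at most $d$} if $f$ and some generators of $\fa$ have degree at most $d$. Over a field, it is \emph{$(\sigma,\tau)$-admissible at $z$} if $(f-f(z))^\sigma\fa^\tau$ is log canonical at $z$.
\end{defn}

Let $\Sigma$ be a smooth affine curve over an algebraically closed field of characteristic zero, and let $t\in\cO(\Sigma)$ have a single, simple zero. Put $W=\A^n\times\Sigma$ and $W_0=\{t=0\}$. Consider a nonzero $f\in\cO(W)$ and a nonzero ideal $\fa\subseteq\cO(W)$, with restrictions $f_0,\fa_0$ to $W_0$.

\begin{thm}\label{thm:geom}
Let $F$ be a prime divisor over $W$ with $\ord_Ft=1$ and with center $\Gamma$. Suppose that $(f_0,\fa_0)$ is $(\sigma,\tau)$-admissible at some point of $\Gamma$, with $\sigma,\tau$ rational. Put
\[
N=\ord_Ff,\qquad \alpha(F)=A(F)-1-\sigma N-\tau\ord_F\fa .
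\]
\begin{enumerate}
\item[(i)] We have $\alpha(F)\ge0$.
\item[(ii)] If $\alpha(F)=0$ and $(f_0,\fa_0)$ has degree at most $d$, then
\[
\codim(\Gamma,W_0)\le(\sigma+\tau)d.
\]
\item[(iii)] Suppose that $N\ge1$. Let $V$ be an irreducible component of the geometric generic fiber of $F\to\Gamma$, and let $u$ be the rational function induced on $V$ by $f/t^N$. If $u$ is constant, then $\alpha(F)\ge\sigma$. If $u$ is non-constant and its geometric generic fiber is reducible, then $\alpha(F)\ge\sigma-\frac12$.
\end{enumerate}
\end{thm}

\subsection{}
We turn to exponential sums. Let $L$ be a non-archimedean local field with valuation ring $\cO$, maximal ideal $\fm=(\varpi)$, and residue field $k$ of cardinality $q$ and characteristic $p$. We normalize by $|\varpi|_L=q^{-1}$ and give $\cO^n$ measure $1$. A bar denotes reduction modulo $\fm$. An additive character $\psi$ of $L$ has \emph{conductor} $m$ if it is trivial on $\fm^m$ but not on $\fm^{m-1}$.

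For $f\in\cO[x_1,\dots,x_n]$, an ideal $\fa$ of this ring, $z\in k^n$ and an integer $j\ge0$, put
\[
E^z_{f,\psi}=\int_{\overline x=z}\psi(f(x))\,|dx|,\qquad
E^z_{f,\psi}(\fa,j)=\int_{\overline x=z,\ \ord\fa(x)\ge j}\psi(f(x))\,|dx| ,
\]
where $x$ runs over $\cO^n$ and $\ord\fa(x)=\min_{g\in\fa}\ord g(x)$.

\begin{thm}[Uniform exponential sums]\label{thm:main}
For every $d\ge1$ there are positive integers $C$ and $M$ with the following property. Let $L$ be a local field in which $M\neq0$, let $n\ge1$, and let $f\in\cO[x_1,\dots,x_n]$ have degree at most $d$. Let $\sigma>0$, and let $Z$ be any subset of $k^n$ such that $\lct_z(\overline f-\overline f(z))\ge\sigma$ for all $z\in Z$. Then, for every $\psi$ of conductor $m\ge2$,
\[
\sum_{z\in Z}|E^z_{f,\psi}|\le C\,|M|_L^{-1}\,m^{\min(n,\lceil d\sigma\rceil)-1}\,q^{-\sigma m}.
\]
\end{thm}

The factor $|M|_L^{-1}$ is $1$ if $p\nmid M$, and it is at most $M$ if $L=\QQ_p$. This gives \eqref{eq:intro}. The theorem contains \cite[Theorem 1.5]{CMN}, because log resolutions of the finitely many singular fibers of a fixed $f$ have good reduction at almost all primes. It is a special case of the following result.

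\begin{thm}[Sums over solutions of congruences]\label{thm:general}
For all integers $d,r\ge1$ there are positive integers $C$ and $M$ with the following property. Let $L$ be a local field in which $M\ne0$, and let $(f,\fa)$ be a pair over $\cO$ of degree at most $d$, in any number $n\geq1$ of variables. Let $\sigma,\tau\ge0$ satisfy $(\sigma+\tau)d\le r$, and suppose that $(\overline f,\overline\fa)$ is $(\sigma,\tau)$-admissible at every point of a set $Z\subseteq k^n$. Then, for all $j\ge0$ and all $\psi$ of conductor $m\ge2$,
\[
\sum_{z\in Z}|E^z_{f,\psi}(\fa,j)|\le C\,|M|_L^{-1}\,(m+j)^{\min(n,r)-1}\,q^{-\sigma m-\tau j}.
\]
\end{thm}

For $f=0$ and $\sigma=0$, this bounds the number of solutions of any system of congruences of bounded degree. We give two further consequences. In the first, $\sigma_p(f)=0$ if $f$ is constant modulo $p$.

\begin{cor}\label{cor:moduli}
For all $d\geq1$ and $\varepsilon>0$ there is $C$ such that
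\[
|S_f(a)|\le C\,a^\varepsilon\prod_{p^m\|a}p^{-\sigma_p(f)m}
\]
for every $a\ge1$ and every integer polynomial $f$ of degree at most $d$, in any number of variables.
\end{cor}

In the second, $J_f$ is the ideal generated by the partial derivatives of $f$.

\begin{cor}\label{cor:jac}
In the setting of Theorem \ref{thm:general}, take $\fa=J_f$, put $\rho=\sigma+\tau/2$, and assume that $2\rho d\le r$. For suitable $C$ and $M$ depending only on $d$ and $r$, we have
\[
\sum_{z\in Z}|E^z_{f,\psi}|\le C\,|M|_L^{-1}\,m^{\min(n,r)-1}\,q^{-\rho m}.
\]
\end{cor}

In characteristic zero, the summation formula for multiplier ideals \cite{Mustata} provides at each critical point $z$ admissible exponents with $\rho=\lct_z\big((f-f(z))+J_f^2\big)$. By \cite{CKM}, this number exceeds $1$ exactly when the fiber of $f$ has a rational singularity at $z$. So for a fixed $f$ and large $p$, Corollary \ref{cor:jac} improves the exponent of \cite{CMN} for all rational singularities.

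\subsection{Remarks on earlier work}
Uniformity in the residue class $z$ was conjectured by Cluckers and Veys \cite{CV}. It was proved in \cite{CN} for thresholds at most $1/2$, and in \cite{CMN} in general, for a fixed $f$ and for subschemes $Z$ of bounded complexity. Nguyen \cite[Theorems B and C]{Nguyen} has estimates for rational singularities whose constants depend only on $n$ and $d$, outside a set of primes that depends on $f$. His exponents $s$ are at least as large as that of Corollary \ref{cor:jac}, but his bounds carry an additional factor $q^{s-1/2}$.

In one variable, bounds in terms of the multiplicities of the critical points modulo $p$ are due to Cochrane and Zheng \cite{CZ}. Estimates independent of $n$ were obtained by Kazhdan and Ziegler \cite{KZ} for polynomials of high rank. Glazer and Mikulincer \cite{GM} proved dimension-free estimates over the real numbers and asked for $p$-adic estimates in unbounded complexity.

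Several ideas below are borrowed. The proof of Theorem \ref{thm:geom}(iii), by extracting one divisor and passing to a cyclic cover, adapts that of \cite[Theorem 1.1]{CMN}. Lemma \ref{lem:degree} is a standard use of Nadel vanishing; compare the bound for cones in \cite{dFEM}. The use of toroidal morphisms and leading terms to study $p$-adic families goes back to Denef \cite{Denef}. The reduction to boundedly many values of $f$ in \S\ref{sec:proofprop} is analogous to the real stationary set method of \cite{BGZZ}.

In \S\ref{sec:opt} we show that the power of $m$ in Theorem \ref{thm:main} is attained and that a factor like $|M|_L^{-1}$ is necessary. We make no attempt to compute $C$ and $M$. For rational singularities our exponent is not optimal in general: we do not prove Corollary \ref{cor:jac} with the motivic oscillation index or the minimal exponent in place of $\rho$.

\section{Log canonical pairs of bounded degree}

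\subsection{Preliminaries}
In this subsection and the next, the ground field is algebraically closed of characteristic zero and all exponents are rational.

\begin{remark}\label{rem:local}
Let $\Gamma\subseteq\A^n$ be irreducible of codimension $c$. Choose a linear projection $\A^n\to\A^{n-c}$ that is dominant on $\Gamma$. Its geometric generic fiber is an affine space $\A^c_K$, in which $\Gamma$ becomes a finite set of points. This base change is a localization followed by a limit of finite \'etale covers. Hence the divisors over $\A^c_K$ whose center is (or contains) one of these points restrict to the divisors over $\A^n$ whose center is (or contains) $\Gamma$. Log discrepancies and orders of vanishing are preserved. The same applies to $\A^n\times\Sigma$. We call this \emph{localizing at $\Gamma$}.
\end{remark}

\begin{lem}\label{lem:degree}
Let $(f,\fa)$ have degree at most $d$, and let $F$ be a divisor over $\A^n$ with center $\Gamma$. Suppose that $f^\sigma\fa^\tau$ is log canonical at the generic point of $\Gamma$ and that $A(F)=\sigma\ord_Ff+\tau\ord_F\fa$. Then $\codim\Gamma\le(\sigma+\tau)d$.
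\end{lem}

\begin{proof}
After localizing, $\Gamma$ is a point $z\in\A^c$. Homogenize $f$ and the generators of $\fa$ in degree $d$. For small $\varepsilon>0$, let $\mathcal J$ be the multiplier ideal on $\PP^c$ of
$(f^\sigma\fa^\tau)^{1-\varepsilon}\fm_z^{\varepsilon A(F)}$.
The point $z$ is isolated in the zero scheme of $\mathcal J$. Since $H^0(\PP^c,\cO(-1))=0$, it follows that $H^1(\PP^c,\mathcal J(-1))\neq0$. If $(\sigma+\tau)d<c$ and $\varepsilon$ is small, this contradicts Nadel vanishing \cite[\S9.4]{Laz}, because $\cO(-1)=\omega_{\PP^c}(c)$.
\end{proof}

\begin{lem}\label{lem:surface}
Let $U$ be a normal $\QQ$-Gorenstein variety, and let $D_1,D_2$ be effective Cartier divisors through a point $\eta$ of codimension $2$. Suppose that $(U,c_1D_1+c_2D_2)$ is log canonical, with $c_1,c_2\ge0$ and $c_1+c_2>3/2$. Then $U$ is regular at $\eta$, and the equations of $D_1,D_2$ form a regular system of parameters there.
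\end{lem}

\begin{proof}
If $\cO_{U,\eta}$ is singular, an exceptional curve of its minimal resolution has log discrepancy at most $1$, which gives $c_1+c_2\le1$. So $\cO_{U,\eta}$ is regular. If both divisors are singular at $\eta$, blowing up $\eta$ gives $2(c_1+c_2)\le2$. So one of them is $\{y=0\}$ for regular parameters $x,y$. If the equation of the other lies in $(y,x^2)$, the monomial valuation with weights $1,2$ on $x,y$ gives $2(c_1+c_2)\le3$, which is also excluded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:geom}}
If $N=0$, we may replace $\sigma$ by $0$. If $N\ge1$, then $f_0$ vanishes on $\Gamma$. In both cases $f_0^\sigma\fa_0^\tau$ is log canonical at the generic point of $\Gamma$. By inversion of adjunction \cite[Theorem 7.5]{Kollar}, so is $t\cdot f^\sigma\fa^\tau$ on $W$. This proves (i).

For (ii), suppose that $\codim(\Gamma,W_0)>(\sigma+\tau)d$. By Lemma \ref{lem:degree}, every divisor over $W_0$ with center $\Gamma$ has positive log discrepancy with respect to $f_0^\sigma\fa_0^\tau$. A log resolution then shows that $f_0^\sigma\fa_0^\tau I_\Gamma^\varepsilon$ is log canonical at the generic point of $\Gamma$ for small $\varepsilon>0$. Inversion of adjunction gives $\alpha(F)\ge\varepsilon\ord_FI_\Gamma>0$.

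For (iii), we may assume that $\sigma>0$, so that $\Gamma\ne W_0$. After localizing, $\Gamma$ is a closed point and $F=V$. Denote the ground field by $K$. Since $N\ge1$, subtracting $\lambda t^N$ from $f$, with $\lambda\in K$, does not change $f_0$. If $u=\lambda$ is constant, then $\ord_F(f-\lambda t^N)\ge N+1$. Applying (i) to $f-\lambda t^N$ gives $\alpha(F)\ge\sigma$.

In the remaining case, the algebraic closure of $K(u)$ in $K(F)$ is the function field of a smooth projective curve $\Sigma'$, and $u\colon\Sigma'\to\PP^1$ has degree at least $2$. As $\A^1$ is simply connected, $u$ is ramified at some point $P$ with $u(P)\ne\infty$. After subtracting $u(P)t^N$ from $f$, we have $\ord_Pu\ge2$.

Assume that $\alpha=\alpha(F)<\sigma-\frac12$. Note that $\sigma\leq1$. Let $D=\operatorname{div}(f)$, and replace $\fa^\tau$ by the $\QQ$-divisor $\Delta$ that is $\tau$ times the average of sufficiently many general members of $\fa$. After shrinking $W$ around $\Gamma$, the pair $(W,W_0+\sigma D+\Delta)$ is log canonical, and $F$ has log discrepancy $\alpha<1$ for it. Scaling the boundary by $1-\varepsilon$ gives a klt pair for which $F$ still has log discrepancy less than $1$. By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $W'\to W$, with $W'$ normal and $\QQ$-factorial, whose only exceptional divisor is $F$. Denote strict transforms by a tilde. Then $(W',\sigma\widetilde D+(1-\alpha)F)$ is log canonical, and
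\begin{equation}\label{eq:div}
\operatorname{div}(f/t^N)=\widetilde D-N\widetilde W_0 .
\end{equation}

Choose a non-constant function on $\Sigma'$ whose only pole is $P$. The normalization of $F$ is projective, so this function has a pole along some prime divisor $\Xi$ on it. The restriction of $\ord_\Xi$ to $K(\Sigma')$ is then a positive multiple of $\ord_P$. Hence $\ord_\Xi u\ge2$. By \eqref{eq:div}, the image of $\Xi$ in $W'$ lies in $\widetilde D$.

Near the generic point of this image, take successive index one covers for $F$ and $\widetilde D$ \cite[5.19 and 5.20]{KM}. We obtain a finite normal cover $U$, \'etale in codimension one, on which the pull-backs $F_U,D_U$ of $F,\widetilde D$ are Cartier. The pair $(U,\sigma D_U+(1-\alpha)F_U)$ is log canonical. Choose a prime divisor above $\Xi$ on the normalization of $F_U$, and let $\eta\in U$ be the image of its generic point. Since $\sigma+1-\alpha>3/2$, Lemma \ref{lem:surface} shows that $\cO_{F_U,\eta}$ is a discrete valuation ring in which the equation of $D_U$ is a uniformizer. By \eqref{eq:div}, the function $u$ has order at most $1$ in this ring. This contradicts $\ord_\Xi u\ge2$. \qed

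\subsection{Jets and linear sections}\label{sec:jets}
Let $(f,\fa)$ be a pair over an algebraically closed field $K$ of any characteristic, and let $z\in K^n$. For integers $a,a'\ge0$, consider the contact locus
\[
\{\gamma\in(K[t]/t^\ell)^n:\ \ord_t(f(\gamma)-f(z))\ge a,\ \ord_t\fa(\gamma)\ge a'\},
\]
where $\ell\ge\max(a,a',1)$. Let $c_z(a,a')$ be its codimension at the constant jet $z$, or $\infty$ if it does not contain that jet. This does not depend on $\ell$. Each irreducible component is stable under $t\mapsto\lambda t$. It therefore has closed image in $\A^n$, and it contains the constant jets at all points of this image.

We use the following result (\cite{ELM} in characteristic zero, \cite{Zhu} in general). An irreducible closed cylinder in the arc space that does not dominate $\A^n$ defines a valuation $v\cdot\ord_F$, with $v$ a positive integer, and has codimension at least $vA(F)$. Conversely, every such valuation is defined by a cylinder of codimension $vA(F)$. Consequently,
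\begin{equation}\label{eq:alljets}
\begin{gathered}
(f,\fa)\text{ is $(\sigma,\tau)$-admissible at $z$ if and only if}\\
c_z(a,a')\ge\sigma a+\tau a'\text{ for all }a,a'.
\end{gathered}
\end{equation}
Taking $v=2$ shows that it suffices to test even $a$.

\begin{lem}\label{lem:finite}
Given $d,r$, there is $\ell\ge1$ such that the following holds in characteristic zero, for all $n$ and all rational $\sigma,\tau\geq0$ with $(\sigma+\tau)d\le r$. A pair of degree at most $d$ is $(\sigma,\tau)$-admissible at $z$ if and only if
\begin{equation}\label{eq:star}
c_z(a,a')\ge\sigma a+\tau a'\qquad\text{for all }a,a'\le\ell.
\end{equation}
\end{lem}

\begin{proof}
Pairs of degree at most $d$ in at most $r$ variables form a family of finite type. Resolving over a stratification of its base, we find $\ell$ such that each of them has a log resolution on which $f$ and $\fa$, when nonzero, have multiplicities at most $\ell$.

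Now let $n$ be arbitrary, let $f(z)=0$, and suppose that $f^\sigma\fa^\tau$ is not log canonical at $z$. If a factor with positive exponent is zero, then \eqref{eq:star} fails for $(1,0)$ or $(0,1)$. Otherwise, let $\lambda\in(0,1)$ be the log canonical threshold of $f^\sigma\fa^\tau$ at $z$. It is computed by a divisor with center $\Gamma\ni z$, and $\codim\Gamma\le r$ by Lemma \ref{lem:degree}. Localizing at $\Gamma$ gives a pair in at most $r$ variables that is not log canonical. Its chosen resolution yields a divisor $F$ over $\A^n$ whose center contains $\Gamma$ and for which $A(F)<\sigma a+\tau a'$. Here $a=\ord_Ff\le\ell$ and $a'=\ord_F\fa\le\ell$, and we take the order to be $0$ for an ignored factor. Since $c_z(a,a')\le A(F)$, condition \eqref{eq:star} fails.
\end{proof}

Fix $d,\ell,\sigma,\tau$ as in the lemma. Let $B_n$ be the affine space over $\ZZ$ of tuples $b=(f,g_1,\dots,g_h)$ of polynomials of degree at most $d$ in $n$ variables, where $h=\binom{n+d}{d}$. Put $\fa=(g_1,\dots,g_h)$. Every pair of degree at most $d$ over a field or a discrete valuation ring comes from such a tuple. By semicontinuity of fiber dimension, \eqref{eq:star} defines an open subscheme
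\[
G_n\subseteq\A^n_\ZZ\times B_n .
\]
It is invariant under adding constants to $f$.

\begin{lem}\label{lem:slice}
There are $n_0\geq1$ and $\delta>0$, depending only on $d,\ell,\sigma,\tau$, with the following property. Let $k$ be a finite field, and let $(f,\fa)$ be a pair over $k$ of degree at most $d$ that satisfies \eqref{eq:star} at $z\in k^n$. Then, for a proportion at least $\delta$ of the $n\times n_0$ matrices $\Lambda$ over $k$, the pull-back of $(f,\fa)$ by $y\mapsto z+\Lambda y$ satisfies \eqref{eq:star} at $0$.
\end{lem}

\begin{proof}
We may assume that $z=0$. Call a matrix with $n$ rows \emph{good} if the pull-back satisfies \eqref{eq:star} at $0$. Fix $n_1\ge(1+\sigma+\tau)\ell$.

We first show that a general $n\times n_1$ matrix over $\overline k$ is good. Fix $a,a'\le\ell$ and put $c=\sigma a+\tau a'$. Over some neighborhood $V$ of $0$, the contact locus has codimension at least $c$. View jets of $\A^{n_1}$ as $n_1\times\ell$ matrices $\gamma$. Those of rank less than $\ell$ have codimension $n_1-\ell+1>c$. On the others, the map $(\Lambda,\gamma)\mapsto\Lambda\gamma$ is smooth. So for general $\Lambda$, the contact locus of the pull-back has codimension at least $c$ over $\Lambda^{-1}(V)$.

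Next, let $\Lambda$ be a good $n\times n'$ matrix. Among the generators of $\fa$, choose $\binom{n'+d}{d}$ whose pull-backs span the pull-backs of all of them. One of the finitely many fixed equations of the complement of $G_{n'}$ is nonzero at the resulting point. This gives a polynomial over $k$ in the matrix entries that is nonzero at $\Lambda$ and is nonzero only at good matrices. Its degree is at most a number $D(n')$ independent of $n$ and $k$.

Fix $e$ with $2^e>D(n_1)$. There is then a good matrix $\Lambda'$ over the extension of $k$ of degree $e$. Write $\Lambda'=\sum_{i=1}^e\omega_i\Lambda_i$, with $(\omega_i)$ a basis of this extension and $\Lambda_i$ defined over $k$. Put $n_0=en_1$. The matrix $(\Lambda_1|\cdots|\Lambda_e)$ restricts to $\Lambda'$ on a linear subspace. Restriction to a linear subspace cannot increase $c_0(a,a')$, so this matrix is good.

We thus have a polynomial of degree at most $D(n_0)$ that is not the zero function on the $n\times n_0$ matrices over $k$, and that is nonzero only at good ones. Reduce its exponents below $q=\#k$, and let $(a_i)$ be the exponents of its lexicographically leading monomial. By induction on the number of variables, it is nonzero on a proportion at least
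\[
\prod_i(1-a_i/q)\ge\prod_i(a_i+1)^{-1}\ge2^{-D(n_0)}
\]
of all matrices.
\end{proof}

\section{Toroidal models and exponential sums}

\subsection{}\label{sec:setup}
Until the end of \S\ref{sec:proofprop}, we fix $n$ and the data $d,\ell,\sigma,\tau$ that define $G=G_n$. We write $B=B_n$, $X=\A^n_\ZZ\times B$ and
\[
r_0=\max\big(1,\min(n,\lfloor(\sigma+\tau)d\rfloor)\big).
\]
All constants, including implied ones, depend only on these data. Our first goal is the following.

\begin{prop}\label{prop:fixed}
There are positive integers $C,M$ such that, for every $L$ in which $M\ne0$, every $b\in B(\cO)$, every $j\ge0$ and every $\psi$ of conductor $m\ge2$,
\[
\sum_{z:\ (z,\overline b)\in G(k)}|E^z_{f,\psi}(\fa,j)|\le C\,|M|_L^{-1}(m+j)^{r_0-1}q^{-\sigma m-\tau j}.
\]
\end{prop}

We may assume that $G$ is non-empty, so that $\sigma\le1$.

We use weak toroidalization \cite[Theorem 1.1]{ADK}. It says that a dominant morphism of varieties over a field of characteristic zero becomes, after projective birational modifications of source and target, a toroidal morphism of smooth varieties with strict normal crossing boundaries. Moreover, the boundary of the new source can be required to contain the inverse image of a given proper closed subset, and its complement embeds as an open subset of the old source.

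Apply this to the morphism from the blow-up of $X_\QQ$ along $\fa$ to $B_\QQ$, and to the zero locus of $f\fa$. We obtain modifications $Y\to X_\QQ$ and $S\to B_\QQ$, with boundary components $F_i$ and $F'_l$, and a toroidal morphism $\phi\colon Y\to S$. The complement $U$ of the boundary of $Y$ is open in $X_\QQ$. The map $T_Y(-\log)\to\phi^*T_S(-\log)$ is surjective, and $\Omega=\Omega^1_{Y/S}(\log)$ is locally free of rank $n$. Regard $dx=dx_1\wedge\dots\wedge dx_n$ as a section of $\det\Omega$, and write
\begin{gather*}
\operatorname{div}(f)=\sum N_iF_i,\qquad \fa\cO_Y=\cO_Y\big(-\textstyle\sum N_i'F_i\big),\\
\operatorname{div}(dx)=\sum\nu_iF_i,\qquad \phi^*F'_l=\sum_i\Theta_{li}F_i.
\end{gather*}
All coefficients are non-negative integers. We view $N,N',\nu$ as linear forms, so that $N(w)=\sum N_iw_i$, and we put
\[
\lambda=\sigma N+\tau N',\qquad\alpha=\nu-\lambda,\qquad\alpha_I=\sum_{i\in I}\alpha_i .
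\]
A set $I$ of indices is \emph{relevant} if $F_I=\bigcap_{i\in I}F_i$ meets the inverse image of $G_\QQ$. In that case so does $F_I^\circ=F_I\smallsetminus\bigcup_{i\notin I}F_i$, and every subset of $I$ is relevant.

Choose finitely many pairs of affine open sets $V\subseteq Y$, $V'\subseteq S$, covering $Y$ and $S$, such that $\phi(V)\subseteq V'$ and the following hold:
\begin{itemize}
\item each $F_i$ that meets $V$ has an equation $y_i$ on $V$;
\item $V'$ has \'etale coordinates $z_l$, which include equations for the boundary components that meet it;
\item there are units $\eta_1,\dots,\eta_n$ on $V\cap U$ such that the $d\eta_a/\eta_a$ form a basis of $\Omega$ on $V$.
\end{itemize}
Choose a $\ZZ$-flat model $\cY$ of $Y$ that is proper over $X$. Blow up the sum of the ideals of the closures of the sets $Y\smallsetminus V$, which does not change $Y$, and refine the cover. We may then assume that the $V$ are the generic fibers of an affine cover of $\cY$ by sets $\Spec R$. We scale the $y_i$ to lie in $R$.

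For each pair, choose finitely many nonzero generators of the $\QQ$-algebra $\cO(V')$, including the $z_l$. Scale them so that their pull-backs lie in $R$, and let $R'$ be the ring they generate. Write each generator as a quotient of integer polynomials on $B$, and let $\cP$ be the set of all these numerators and denominators. Add one more nonzero polynomial to $\cP$, so that over
\[
B^\circ=\{b: P(b)\ne0\text{ for all }P\in\cP\}
\]
the map $S\to B_\QQ$ is an isomorphism, the boundary of $S$ is empty, and $U$ meets every fiber.

Finally, choose $M$ so that all these data and their properties spread out over $\ZZ[1/M]$. In particular, if $I$ is not relevant, then $F_I$ misses the inverse image of $G$ over $\ZZ[1/M]$. We will replace $M$ by a multiple finitely many times.

\subsection{Leading terms}
Let $T_I\to F_I^\circ$ be the product of the line bundles $\cO(F_i)$, $i\in I$, with their zero sections removed. Define $T'_J$ over $S$ in the same way. Let $J$ be the set of $l$ such that $\Theta_{li}>0$ for some $i\in I$.

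Near a point $P\in F_I^\circ$, we can write $\phi^*z_l=v_l\prod_{i\in I}y_i^{\Theta_{li}}$ for $l\in J$, and $f=v\prod_{i\in I}y_i^{N_i}$, with units $v_l,v$. The formulas
\[
\phi_I(P,\xi)=\Big(\phi(P),\big(v_l(P)\textstyle\prod_i\xi_i^{\Theta_{li}}\big)_l\Big),\qquad u_I(P,\xi)=v(P)\prod_i\xi_i^{N_i}
\]
define morphisms $\phi_I\colon T_I\to T'_J$ and $u_I\colon T_I\to\A^1$. We also have the projection $x_I\colon T_I\to\A^n$. The differential of $\phi_I$ is the pull-back of the logarithmic differential of $\phi$. Hence $\phi_I$ is smooth of relative dimension $n$.

Let $O$ be a discrete valuation ring in which $M$ is invertible, with uniformizer $\varpi$. An $O$-point $y$ of $\cY$ with generic point in $U$ has an \emph{order vector} $w(y)=(\ord y^*F_i)_i$. If $I$ is the support of this vector, then $y$ also has a \emph{leading term} $\ldt(y)$ in $T_I$, given by the reductions of $y$ and of the $\varpi^{-w_i}y_i(y)$. The same definitions apply to $S$.

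A point $b\in B(O)$ with generic point in $B^\circ$ lifts uniquely to $S$. Let $w$ be a vector of non-negative integers with support $I$ and with $\Theta w=w(b)$. We put $T_{I,b}=\phi_I^{-1}(\ldt(b))$.

\begin{lem}\label{lem:model}
The variety $T_{I,b}$ is covered by the special fibers of smooth $O$-schemes $\cW$, with morphisms $\cW\to\A^n_O$ that are open immersions on the generic fibers and that reduce to $x_I$. On $\cW$, the form $\varpi^{-\nu(w)}dx$ generates $\Omega^n_{\cW/O}$, the function $\varpi^{-N(w)}f$ is a unit reducing to $u_I$, and $\fa=(\varpi^{N'(w)})$. The $O$-points of $\cW$ reducing to $\xi$ are the points $y$ above $b$ with $w(y)=w$ and $\ldt(y)=\xi$.
\end{lem}

\begin{proof}
Work over $O$, near a point of $F_I^\circ$, on charts that meet only the boundary components indexed by $I$ and $J$. Adjoin units $\xi_i$ with $y_i=\varpi^{w_i}\xi_i$ to the chart of $\cY$. Do the same on the chart of $S$, using $w(b)$. Both resulting schemes are smooth over $O$. As $\Theta w=w(b)$, the map $\phi$ induces a morphism between them. It reduces to $\phi_I$, so it is smooth. Let $\cW$ be its fiber over the section $b$. The pull-back of $\Omega$ to $\cW$ is $\Omega^1_{\cW/O}$, and all assertions follow.
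\end{proof}

We use the lemma in two ways. First, let $O=\cO$, with $p\nmid M$. Almost every $x\in\cO^n$ lifts uniquely to a point $y$ above $b$. By Hensel's lemma, for $\xi\in T_{I,b}(k)$,
\begin{equation}\label{eq:measure}
\operatorname{vol}\{x: w(y)=w,\ \ldt(y)=\xi\}=q^{-n-\nu(w)}.
\end{equation}
The second use is geometric.

\begin{remark}\label{rem:divisor}
Let $\xi\in T_I(\CC)$ lie over $G$, and let $w=\mathbf 1_I$ be the indicator vector of $I$. There is a germ $b$ of a smooth complex curve mapping to $S$, with generic point in $B^\circ$, order vector $\Theta w$ and leading term $\phi_I(\xi)$. Indeed, prescribe the leading terms of the \'etale coordinates and take general higher terms. By Lemma \ref{lem:model}, the component $T$ of $T_{I,b}$ through $\xi$ is a divisor $F$ as in Theorem \ref{thm:geom}. Its center is the closure of $x_I(T)$, and
\[
A(F)=\nu(w)+1,\qquad \ord_Ff=N(w),\qquad\alpha(F)=\alpha_I .
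\]
The admissibility hypothesis holds at $x_I(\xi)$ by Lemma \ref{lem:finite}. In particular, $\alpha_i\ge0$ whenever $\{i\}$ is relevant.
\end{remark}

The next lemma determines the power of $m$.

\begin{lem}\label{lem:count}
Let $I$ be relevant. For every vector $v$, every real $s$ and every $q\ge2$,
\[
\sum_{w\in\ZZ_{\geq0}^I,\ \Theta w=v,\ \lambda(w)\ge s}q^{-\nu(w)}\le C(1+|s|)^{r_0-1}q^{-s}.
\]
\end{lem}

\begin{proof}
Put $I_0=\{i\in I:\alpha_i=0\}$ and $I_{00}=\{i\in I_0:\nu_i=0\}$. Let $\mathcal K$ be the common kernel of $\Theta$ and $\nu$ on $\QQ^{I_0}$. We claim that
\begin{equation}\label{eq:kernel}
\mathcal K\cap\QQ^{I_{00}}=0\qquad\text{and}\qquad\dim\mathcal K\le r_0-1.
\end{equation}

Grant this. Fix the coordinates of $w$ outside $I_0$, and fix $s'=\lambda(w)$. The remaining coordinates lie in a translate of $\mathcal K$. They are therefore determined by at most $r_0-1$ coordinates $w_i$ with $\nu_i>0$, and each of these lies in $[0,s']$. Now write $q^{-\nu(w)}=q^{-s'}q^{-\alpha(w)}$. The coordinates outside $I_0$ contribute convergent geometric series. Summing over $s'\ge\max(s,0)$, which has bounded denominator, gives the lemma.

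To prove \eqref{eq:kernel}, let $I'\subseteq I_0$ be non-empty, and take $T\subseteq T_{I',b}$ as in Remark \ref{rem:divisor}, with center $\Gamma$. Let $\mathbb T$ be the subtorus of $\mathbb G_m^{I'}$ whose space of cocharacters is the kernel of $\Theta$ on $\QQ^{I'}$. Put $c=\dim\mathbb T$. This torus acts freely on $T$ and preserves $x_{I'}$. Hence $c\le\codim(\Gamma,\A^n)$.

For $I'=I_{00}$, the morphism $\cW\to\A^n_O$ is \'etale. So $\Gamma=\A^n$ and $c=0$. This is the first part of \eqref{eq:kernel}.

For $I'=I_0$, Theorem \ref{thm:geom}(ii) gives $\codim\Gamma\le r_0$. It remains to show that if $c=\codim\Gamma\ge1$, then $\nu$ is nonzero on the cocharacters of $\mathbb T$.

Take a general point of $T$, with image $P\in Y$. After renumbering, $dx_{c+1},\dots,dx_n$ are linearly independent in the cotangent space of $T$, which is the fiber of $\Omega$ at $P$. So
\[
(\phi,x_{c+1},\dots,x_n)\colon Y\to S\times\A^{n-c}
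\]
is log smooth at $P$, of relative dimension $c$. By \cite[Theorem 3.5]{Kato}, it is formally a toric morphism. We can therefore choose formal coordinates at $P$, including equations $y_i$ of the $F_i$ for $i\in I_0$, so that this morphism is invariant when $\mathbb T$ scales the $y_i$ and fixes the other coordinates.

A basis $\delta_1,\dots,\delta_c$ of $\operatorname{Lie}\mathbb T$ is then a basis of the relative logarithmic vector fields. Hence
\[
\det(\delta_ax_{a'})_{1\le a,a'\le c}=(\text{unit})\cdot\prod_{i\in I_0}y_i^{\nu_i}.
\]
Since the $\delta_a$ commute, the determinant equals $\sum_a\delta_a(x_1\Delta_a)$, where the $\Delta_a$ are the cofactors of the entries $\delta_ax_1$. The $\delta_a$ act diagonally on monomials, so no $\mathbb T$-invariant monomial occurs in this sum. Thus $\prod y_i^{\nu_i}$ is not invariant, as required.
\end{proof}

\subsection{Sums over the residue field}
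The following consequence of Deligne's theorem is well known; compare \cite{Katz}.

\begin{lem}\label{lem:weil}
Let $V$ be a geometrically irreducible variety of dimension $s$ over $\FF_q$, and let $u$ be a non-constant regular function on $V$. Suppose that $(V,u)$ has bounded complexity and that $p$ is large in terms of this bound. For every nontrivial additive character $\chi$ of $\FF_q$,
\[
\sum_{\xi\in V(\FF_q)}\chi(u(\xi))=O(q^{s-1/2}).
\]
If the geometric generic fiber of $u$ is irreducible, then the sum is $O(q^{s-1})$. The implied constants depend only on the complexity.
\end{lem}

\begin{proof}
The pairs $(V,u)$ belong to a family of finite type over $\ZZ$. By constructibility and Abhyankar's lemma, for large $p$ the sheaves $\mathcal F_i=R^iu_!\overline{\QQ}_2$ on $\A^1$ are tame, with bounded ranks and boundedly many singular points. So $H^2_c(\A^1,\mathcal F_i\otimes\mathcal L_\chi)=0$, and the other cohomology groups have bounded dimension. By \cite[3.3.1]{Deligne}, the contribution of $\mathcal F_i$ to the sum is $O(q^{(i+1)/2})$. As $i\le2s-2$, the first assertion follows. In the second case, the trace function of $\mathcal F_{2s-2}$ equals $q^{s-1}$ outside boundedly many points, so its contribution is $O(q^{s-1})$.
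\end{proof}

\begin{lem}\label{lem:strata}
After enlarging $M$, the following holds for $p\nmid M$. Let $I$ be relevant, with $N(\mathbf 1_I)\ge1$. For every $b$ as in Lemma \ref{lem:model} and every nontrivial additive character $\chi$ of $k$,
\[
\sum_{z:\ (z,\overline b)\in G(k)}\ \Big|\sum_{\xi\in T_{I,b}(k),\ x_I(\xi)=z}\chi(u_I(\xi))\Big|\le Cq^{n-\sigma+\alpha_I}.
\]
\end{lem}

\begin{proof}
If $\alpha_I\ge\sigma$, it is enough to count points. Suppose that $\alpha_I<\sigma$. Call a geometric point $\xi$ of $T_I$ over $G$ \emph{good} if the following hold:
\begin{itemize}
\item the fiber of $(\phi_I,x_I)$ through $\xi$ has only one irreducible component $V$ containing $\xi$;
\item $u_I$ is non-constant on $V$;
\item if $\alpha_I<\sigma-\frac12$, then $u_I|_V$ has irreducible geometric generic fiber.
\end{itemize}
Call the other points over $G$ \emph{bad}. These conditions are constructible.

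By Remark \ref{rem:divisor}, Theorem \ref{thm:geom}(iii) and generic smoothness, the bad points of any complex fiber of $\phi_I$ form a set of dimension less than $n$. The set of points of $T'_J$ where this fails is constructible and has no complex points. So it lies over finitely many primes, which we invert. The bad points now contribute $O(q^{n-1})$, which suffices since $\sigma\le1$.

The good $k$-points lie on components $V$ that are defined over $k$. Apply Lemma \ref{lem:weil} to each such $V$, with the other components of its fiber removed. In both ranges of $\alpha_I$, the sum over it is $O(q^{\dim V-\sigma+\alpha_I})$. Finally, the sum of $q^{\dim V}$ over all $z$ and $V$ is $O(q^n)$. Indeed, the fibers of $T_{I,b}\to\A^n$ of dimension at least $s$ lie over a set of dimension at most $n-s$ and of bounded complexity.
\end{proof}

\subsection{Volumes}
From now on $L$ is any local field in which $M\neq0$, and $e=\ord M$. If $e>0$, then $L$ has characteristic zero. For $b\in B(\cO)$, put
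\[
\mu_z(b;a,j)=\operatorname{vol}\{x\in\cO^n:\overline x=z,\ \ord f(x)\ge a,\ \ord\fa(x)\ge j\}.
\]

\begin{lem}\label{lem:volume}
Suppose that $e>0$ and $b\in B(\cO)\cap B^\circ(L)$. For all $a,j\ge0$,
\[
\sum_{z:\ (z,\overline b)\in G(k)}\mu_z(b;a,j)\le q^{O(e)}(1+a+j)^{r_0-1}q^{-\sigma a-\tau j}.
\]
\end{lem}

\begin{proof}
Almost every $x$ lifts to a point $y\in\cY(\cO)$, and we may restrict to the points $y$ that lie in one chart $\Spec R$. Put $w_i=\ord y_i(y)$, with $w_i=0$ if $F_i$ misses $V$.

Each of $f$, $\eta_a$, $dx/\bigwedge(d\eta_a/\eta_a)$ and the equations of the $\phi^*F'_l$ is a monomial in the $y_i$ times a unit of $R[1/M]$. Also, $\fa R[1/M]$ is generated by a monomial. A fixed unit of $R[1/M]$ has order $O(e)$ at $y$. Hence the points in question satisfy
\[
\lambda(w)\ge\sigma a+\tau j-O(e),\qquad\Theta w=v+O(e),
\]
where $v$ depends only on $b$ and the chart. For fixed $w$, each $\ord\eta_a$ takes $O(e)$ values, and $|dx|=q^{-\nu(w)+O(e)}|\bigwedge d\eta_a/\eta_a|$. The map $(\eta_1,\dots,\eta_n)$ is \'etale on the fiber of $V\cap U$ over $b$, and its fibers have bounded cardinality. By the change of variables formula, the points with given $w$ have measure at most $q^{-\nu(w)+O(e)}$.

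Fix generators of the ideal of $X\smallsetminus G$. One of them, say $\Phi$, is a unit at $(x,b)$. If $I$ is a set of components meeting $V$ that is not relevant, then $\Phi$ vanishes on $F_I$. So $(M\Phi)^c\in(y_i:i\in I)R$ for a constant $c$, and $\min_{i\in I}w_i\le ce$. It follows that $I=\{i:w_i>ce\}$ is relevant. There are $q^{O(e)}$ choices for the coordinates of $w$ outside $I$ and for $\Theta w$. Lemma \ref{lem:count} completes the proof.
\end{proof}

\begin{lem}\label{lem:constant}
There is a positive integer $c_0$ with the following property. If $b,b'\in B(\cO)\cap B^\circ(L)$ satisfy
\[
\ord\big(P(b')/P(b)-1\big)>c_0e\qquad\text{for all }P\in\cP,
\]
then $\mu_z(b;a,j)=\mu_z(b';a,j)$ for all $z,a,j$.
\end{lem}

\begin{proof}
Suppose first that $e=0$. The lift of $b$ to $S$ lies in some chart $\Spec R'[1/M]$. The values of each generator of $R'$ at $b$ and $b'$ have ratio in $1+\fm$. So the lift of $b'$ lies in the same chart, and it has the same order vector and leading term. The assertion follows from Lemma \ref{lem:model} and \eqref{eq:measure}.

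Now let $e>0$. It suffices to compare the points above $b$ and $b'$ in one fiber of the reduction map $\cY(\cO)\to\cY(k)$. This fiber lies in a chart $\Spec R$. By symmetry, we may assume that it contains a point above $b$. Then $b$ and $b'$ are $\cO$-points of $\Spec R'$, congruent modulo $M^{c_0}$.

Lift the vector fields $z_l\,\partial/\partial z_l$ on $V'$ to logarithmic vector fields $\widetilde\theta_l$ on $V$, once and for all. These preserve the ideals $(f)$ and $\fa$. Their Lie derivatives multiply the relative form $dx$ by regular functions. We may assume that all this is defined over $\ZZ[1/M]$. Put
\[
\varepsilon_l=\log\frac{z_l(b')}{z_l(b)}\in M^{c_0}\fm,\qquad
\theta=\sum_l\varepsilon_lz_l\frac{\partial}{\partial z_l},\qquad\widetilde\theta=\sum_l\varepsilon_l\widetilde\theta_l .
\]
Let $c_1\ge2$ be a constant. If $c_0$ is large enough, then these derivations map each of $R'\otimes\cO$, $R\otimes\cO$, $f(R\otimes\cO)$, $\fa(R\otimes\cO)$ and $(R\otimes\cO)\,dx$ into $M^{c_1}$ times itself.

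Since $p\mid M$, the series $\exp\theta$ and $\exp\widetilde\theta$ converge. They define compatible automorphisms of the $p$-adic completions, congruent to the identity modulo $M^{c_1}$. The first sends $b$ to a point with the same coordinates $z_l$ as $b'$. This point is congruent to $b'$ modulo $M^{c_1}$, and the $z_l$ are \'etale over $\ZZ[1/M]$. So it equals $b'$ if $c_1$ is large enough.

The second automorphism therefore maps the points above $b$ bijectively onto those above $b'$. It preserves the reduction, $\ord f$, $\ord\fa$ and the measure $|dx|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fixed}}\label{sec:proofprop}
The sums depend only on $b$ modulo $\fm^{m+j}$, so we may assume that $b\in B^\circ(L)$. For $s\in\cO$, let $b_s$ be obtained from $b$ by replacing $f$ with $f-s$. Then
\begin{equation}\label{eq:layers}
E^z_{f,\psi}(\fa,j)=\sum_{s\in\cO/\fm^m}\psi(s)\,\mu_z(b_s;m,j).
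\end{equation}
The $P(b_s)$, for $P\in\cP$, are nonzero polynomials in $s$. Together they have boundedly many roots $\omega$ in an algebraic closure of $L$. Put $m'=m-1-c_0e$.

Suppose that $\ord(s-\omega)<m'$ for all $\omega$. Then Lemma \ref{lem:constant} shows that $\mu_z(b_{s'};m,j)$ is constant for $s'\in s+\fm^{m-1}$. So this coset contributes $0$ to \eqref{eq:layers}. The remaining $s$ form boundedly many cosets $\beta+\fm^{\max(m',0)}$, which do not depend on $z$. We can choose each $\beta$ with $b_\beta\in B^\circ(L)$. After replacing $f$ by $f-\beta$, it is enough to bound the integrals restricted to $\ord f\ge\max(m',0)$.

If $e>0$, Lemma \ref{lem:volume} gives the bound $q^{O(e)}(m+j)^{r_0-1}q^{-\sigma m-\tau j}$. This is the required estimate, with a power of $M$ in place of $M$.

If $e=0$, then $m'=m-1\geq1$. Decompose the domain by order vectors and leading terms, and use \eqref{eq:measure}. Only vectors $w$ with relevant support $I$, with $\Theta w=w(b)$ and with $N'(w)\ge j$ occur.

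A vector with $N(w)\ge m$ contributes $O(q^{-\nu(w)})$, and it satisfies $\lambda(w)\ge\sigma m+\tau j$. These vectors are handled by Lemma \ref{lem:count}.

If $N(w)=m-1$, then $\psi(f(x))=\chi(u_I(\xi))$, where $\chi(\overline a)=\psi(\varpi^{m-1}a)$. By Lemma \ref{lem:strata}, such a vector contributes $O(q^{-\nu(w)-\sigma+\alpha_I})$. Write $w=\mathbf 1_I+w'$ with $w'\in\ZZ_{\geq0}^I$. Then
\[
\nu(w)-\alpha_I=\lambda(\mathbf 1_I)+\nu(w'),\qquad\lambda(w')\ge\sigma(m-1)+\tau j-\lambda(\mathbf 1_I).
\]
Lemma \ref{lem:count}, applied to $w'$, bounds the total by $C(m+j)^{r_0-1}q^{-\sigma m-\tau j}$. \qed

\subsection{Eliminating the number of variables}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Take $\ell$ as in Lemma \ref{lem:finite}. By \eqref{eq:alljets}, condition \eqref{eq:star} holds at all points of $Z$. We will use only this.

We first reduce to finitely many rational pairs $(\sigma,\tau)$. Consider the polygon of all $(\sigma',\tau')$ with
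\[
\sigma',\tau'\ge0,\qquad(\sigma'+\tau')d\le r,\qquad\sigma'a+\tau'a'\le\lceil\sigma a+\tau a'\rceil\quad(a,a'\le\ell).
\]
It contains $(\sigma,\tau)$. Since codimensions are integers, \eqref{eq:star} holds on $Z$ for each of its points. For given $m$ and $j$, some vertex satisfies $\sigma'm+\tau'j\ge\sigma m+\tau j$. Only finitely many polygons occur for given $d,r$, and their vertices are rational. So we may fix rational $\sigma,\tau$.

Let $n_0,\delta$ be as in Lemma \ref{lem:slice}. For $n\le n_0$, apply Proposition \ref{prop:fixed}. Suppose that $n>n_0$. Let $\Psi(x)$ be $\psi(f(x))$ if $\ord\fa(x)\ge j$, and $0$ otherwise. For an $n\times n_0$ matrix $\Lambda$ over $\cO$, let $Z_\Lambda$ be the set of $z\in Z$ for which the pull-back of $(\overline f,\overline\fa)$ by $y\mapsto z+\overline\Lambda y$ satisfies \eqref{eq:star} at $0$. For $z\in k^n$ and $v\in k^{n_0}$, translation invariance gives
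\[
\int_{\overline x+\overline\Lambda v=z}\ \int_{\overline y=v}\Psi(x+\Lambda y)\,|dy|\,|dx|=q^{-n_0}E^z_{f,\psi}(\fa,j).
\]
Taking absolute values and summing over $v$ and $z\in Z_\Lambda$, we get
\[
\sum_{z\in Z_\Lambda}|E^z_{f,\psi}(\fa,j)|\le\int_{\cO^n}\ \sum_{v:\ \overline x+\overline\Lambda v\in Z_\Lambda}\Big|\int_{\overline y=v}\Psi(x+\Lambda y)\,|dy|\Big|\,|dx| .
\]
For each $x$, the pull-back of $(f,\fa)$ by $y\mapsto x+\Lambda y$ is a pair over $\cO$ of degree at most $d$ in $n_0$ variables. Its reduction satisfies \eqref{eq:star} at every $v$ in the inner sum. By Proposition \ref{prop:fixed}, the integrand is at most
\[
C|M|_L^{-1}(m+j)^{\min(n,r)-1}q^{-\sigma m-\tau j}.
\]
Now average over $\Lambda$. Each $z\in Z$ lies in $Z_\Lambda$ with probability at least $\delta$, so the theorem holds with $C/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $Z$ is non-empty, then $\sigma\le1$. Apply Theorem \ref{thm:general} with $\fa=(1)$, $\tau=0$, $j=0$ and $r=\lceil d\sigma\rceil\le d$.
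\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:moduli}]
By the Chinese remainder theorem, $S_f(a)$ is the product over $p^m\|a$ of sums $\sum_zE^z_{f,\psi}$ over $\QQ_p$, with $\psi$ of conductor $m$. The product of the factors $Cm^{d-1}$ is $O(a^\varepsilon)$ by the divisor bound. In view of Theorem \ref{thm:main}, it remains to bound the sums with $m=1$ by $C(d)p^{-\sigma_p(f)}$. We may assume that $p$ is large in terms of $d$ and that $\overline f$ is non-constant.

Choose a direction in $\FF_p^n$ at which the top-degree form of $\overline f$ does not vanish. Weil's bound on the lines in this direction gives $(d-1)p^{-1/2}$. This suffices if $\sigma_p(f)\le\frac12$.

Otherwise no fiber of $\overline f$ has a multiple component. So $\overline f$ is not of the form $P(g)$ over $\overline\FF_p$ with $\deg P\ge2$. By the theorems of Bertini \cite[Chapter 3]{Schinzel}, its geometric generic fiber is irreducible, and the same holds for its restriction to a general affine plane. For polynomials in two variables, this property is constructible of bounded complexity. It therefore holds wherever some nonzero polynomial of bounded degree in the coefficients of the affine map $\A^2\to\A^n$ does not vanish. Thus it holds for all but a proportion $O(1/p)$ of these maps over $\FF_p$. Averaging Lemma \ref{lem:weil} over them gives the bound $O(1/p)$.
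\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jac}]
Integrating over cosets of $(\fm^{\lceil m/2\rceil})^n$ gives
$E^z_{f,\psi}=E^z_{f,\psi}(J_f,\lfloor m/2\rfloor)$.
For even $m$, the result follows from Theorem \ref{thm:general}. For odd $m$ we lose a factor $q^{\tau/2}$, which can be absorbed in $|M|_L^{-1}$ if $p=2$. So let $p$ be odd and $m=2s+1$. Only critical points $z$ of $\overline f$ contribute. Let $\kappa$ be the rank of the Hessian of $\overline f$ at $z$.

On a coset $x+\varpi^s\cO^n$ with $\ord J_f(x)\ge s$, we have
\[
f(x+\varpi^sy)\equiv f(x)+\varpi^{2s}Q(\overline y)\pmod{\fm^m}.
\]
Here $Q$ has degree at most $2$, and its quadratic part has rank $\kappa$ and depends only on $z$. The critical points of $Q$ correspond to the points with $\ord J_f\ge s+1$. If there are none, then the integral over the coset vanishes. Otherwise they have relative measure $q^{-\kappa}$, and $Q$ is constant on them. Evaluating the Gauss sum gives
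\begin{equation}\label{eq:gauss}
|E^z_{f,\psi}|=q^{\kappa/2}\,|E^z_{f,\psi}(J_f,s+1)| .
\end{equation}
For the points with $\kappa\le\tau$, the required bound follows from \eqref{eq:gauss} and Theorem \ref{thm:general}.

Suppose that $\tau<\kappa\le2\rho$. We claim that $(\overline f,J_{\overline f})$ is $(\rho-\kappa/2,\kappa)$-admissible at $z$, which reduces this case to the previous one. By \eqref{eq:alljets}, we must show that
\[
c_z(a,a')\ge(\rho-\kappa/2)a+\kappa a'\qquad\text{for even }a.
\]
If $a\ge2a'$, then the right-hand side is at most $\sigma a+\tau a'$. If $a\le2a'$, choose formal coordinates in which $\overline f-\overline f(z)=x_1^2+\dots+x_\kappa^2+g(x_{\kappa+1},\dots,x_n)$. The contact locus is then defined by $\ord x_i\ge a'$ for $i\le\kappa$, together with $\ord g\ge a$ and $\ord J_g\ge a'$. Hence
\[
c_z(a,a')\ge c_z(a,a/2)+\kappa(a'-a/2)\ge\rho a+\kappa(a'-a/2),
\]
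as claimed.

Finally, suppose that $\kappa>2\rho$. By \eqref{eq:gauss} and Hensel's lemma,
\[
|E^z_{f,\psi}|\le q^{\kappa/2-n-\kappa s}\le q^{-n-\rho(m-2)}.
\]
The ideal $J_{\overline f}$ contains $\kappa$ members of a regular system of parameters at $z$, so $J_{\overline f}^{2\rho}$ is log canonical there. Apply Theorem \ref{thm:general} to the pair $(0,J_f)$, with exponents $(0,2\rho)$, conductor $2$ and $j=1$. It shows that there are at most $C|M|_L^{-1}q^{n-2\rho}$ such points $z$. This completes the proof.
\end{proof}

\subsection{Optimality of the bounds}\label{sec:opt}
For non-rational singularities, the exponent $\sigma$ in Theorem \ref{thm:main} cannot be increased, already for a fixed polynomial \cite[\S3.4]{CMN}. We conclude with examples concerning the other factors.

\begin{remark}[The power of $m$]
Let $f=(x_1\cdots x_r)^a$ with $a\ge2$ and $n\geq r$. Then $d=ra$, $\sigma=1/a$ and $d\sigma=r$. Suppose that $p\nmid a$ and $a\mid m$. The integral of $\psi(f)$ vanishes on each set where $x_1,\dots,x_r$ have fixed orders and $\ord f\le m-2$. The value $\ord f=m-1$ does not occur. Hence
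\[
\sum_zE^z_{f,\psi}=\operatorname{vol}\{\ord f\ge m\}\ge2^{-r}\binom{m/a+r-1}{r-1}q^{-\sigma m}.
\]
So the power $m^{\lceil d\sigma\rceil-1}$ is attained.
\end{remark}

\begin{remark}[The dependence on the field]
Let $f=x^p$, so that $\lct_z(\overline f-\overline f(z))=1/p$ for all $z$. Take $L=\FF_p(\!(t)\!)$ and $m$ with $p\nmid m-1$, and let $\psi$ be given by the coefficient of $t^{m-1}$. Then $\psi(f(x))=1$ for all $x$, so there is no decay. Thus Theorem \ref{thm:main} cannot hold in all characteristics.

If $L$ is totally ramified of degree $e\ge m$ over $\QQ_p$, then $\cO/\fm^m\simeq\FF_p[t]/t^m$, and the same happens for a suitable $\psi$. For $e\ge3$ we can take $m=e$ or $m=e-1$. The constant in the estimate is then at least $p^{(e-1)/p}=p^{-1/p}|p|_L^{-1/p}$. So a positive power of $|p|_L^{-1}$ is needed for each prime $p\le d$.
\end{remark}

\end{document}
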